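\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=1.25in,vmargin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand\M{\mathcal{M}}
\newcommand\cC{\mathcal{C}}
\newcommand\cO{\mathcal{O}}
\newcommand\cP{\mathcal{P}}
\newcommand\cX{\mathcal{X}}
\newcommand\PP{\mathbb{P}}
\newcommand\C{\mathbb{C}}
\newcommand\Q{\mathbb{Q}}
\newcommand\bY{\mathbf{Y}}
\newcommand\bT{\mathbf{T}}
\newcommand\ol{\overline}
\DeclareMathOperator{\wid}{width}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\HH}{H}

\title{An affine stratification of the moduli space of curves}
\author{Claude}
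\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Looijenga's conjecture that the moduli space of genus $g$ curves can be stratified by $g-1$ affine varieties. The proof works in every characteristic. As an application, the complex moduli space is a union of $g-1$ Stein open sets. The main new tool is a general theorem that builds an affine stratification of a variety out of a fibration of a finite cover.
\end{abstract}

\section{Introduction}

Fix an algebraically closed field $k$ and some $g\ge 2$. Let $\M_g$ be the coarse moduli space of smooth projective genus $g$ curves over $k$. This quasiprojective variety has dimension $3g-3$, and several theorems suggest that it is $g-2$ steps away from being affine. Over $\C$, its complete subvarieties have dimension at most $g-2$ (Diaz \cite{Diaz}), its rational cohomology vanishes above degree $(3g-3)+(g-2)$ (Harer \cite{Harer}), and its tautological ring vanishes above degree $g-2$ (Looijenga \cite{Loo95}).

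\paragraph{Affine stratifications.}
An {\em affine stratification of length $q$} of a variety $X$ is a chain of closed subsets
\[X=Z_0\supseteq Z_1\supseteq\cdots\supseteq Z_{q}\supseteq Z_{q+1}=\emptyset\]
such that each of the $q+1$ strata $Z_i\setminus Z_{i+1}$ is affine. Looijenga proposed the following geometric explanation for the number $g-2$; see \cite{RothVakil}.

\begin{conjecture}[Looijenga]\label{conj}
The variety $\M_g$ has an affine stratification of length $g-2$.
\end{conjecture}

He also made the stronger conjecture that $\M_g$ is a union of $g-1$ affine open sets \cite{FaberLooijenga}.

\paragraph{Previous work.}
For $g\le 5$, Conjecture \ref{conj} was proved by Fontanari--Looijenga \cite{FontanariLooijenga}, and its stronger form by Fontanari--Pascolutti \cite{FontanariPascolutti}. The stratifications in \cite{Diaz,Loo95} only have quasi-affine strata, and the strata of Arbarello's Weierstrass flag are usually not affine \cite{ArbarelloMondello}. The stronger conjecture was announced in the preprint \cite{Loo98}, but the later literature treats both as open; see \cite{Mondello,ChenYu}. On the cohomological side, Mondello \cite{Mondello} bounded the Dolbeault cohomological dimension of $\M_g$ above by $2g-2$, and Fullarton--Putman \cite{FullartonPutman} bounded its coherent cohomological dimension below by $g-2$.

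\paragraph{Main theorem.}
We prove Conjecture \ref{conj}. We also prove the versions proposed in \cite{RothVakil} for the moduli space $\M_{g,n}$ of pointed curves and the moduli space $\M^{\mathrm{rt}}_{g,n}$ of curves with rational tails.

\begin{maintheorem}\label{main:strat}
For $g\ge 2$, the variety $\M_g$ has an affine stratification of length $g-2$. For $n\ge1$, the varieties $\M_{g,n}$ and $\M^{\mathrm{rt}}_{g,n}$ have affine stratifications of lengths $g-1$ and $g-2+n$.
\end{maintheorem}

\begin{remark}
An affine stratification of $X$ of length $q$ forces coherent cohomology to vanish above degree $q$, and constructible cohomology to vanish above degree $\dim X+q$ \cite[\S4]{RothVakil}. Over $\C$, the lengths for $\M_g$ and $\M_{g,n}$ are therefore optimal, by the lower bounds in \cite{FullartonPutman} and \cite{BBP}. In turn, those lower bounds are sharp.
\end{remark}

\paragraph{Application to open covers.}
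Siu \cite{Siu} proved that a closed Stein subspace of a complex space has a Stein open neighborhood. Applying this to $Z_i\setminus Z_{i+1}$ inside $\M_g\setminus Z_{i+1}$ gives the analytic form of Looijenga's covering conjecture.

\begin{maintheorem}\label{main:stein}
For $g\ge2$, the complex space $\M_g(\C)$ is a union of $g-1$ Stein open sets.
\end{maintheorem}

\begin{remark}
We do not prove that these sets can be taken Zariski open. That problem remains open for $g\ge6$.
\end{remark}

\paragraph{Finite covers.}
A {\em finite cover} is a finite surjective morphism. The {\em width} of a variety $X$ is the least $q$ such that some finite cover of $X$ has an affine morphism to $\PP^q$. Since $(\PP^1)^q$ is a finite cover of $\PP^q$, we can equally well use $(\PP^1)^q$ as the target. Theorem \ref{main:strat} is the combination of the next two theorems.

\begin{maintheorem}\label{main:descent}
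A quasiprojective variety of width at most $q$ has an affine stratification of length $q$.
\end{maintheorem}

\begin{maintheorem}\label{main:width}
For $g\ge2$ and $n\ge1$, the widths of $\M_g$, $\M_{g,n}$, and $\M_{g,n}^{\mathrm{rt}}$ are at most $g-2$, $g-1$, and $g-2+n$.
\end{maintheorem}

A flag of linear subspaces of $\PP^q$ stratifies the finite cover, but pushing this stratification down does not prove Theorem \ref{main:descent}. The image of a hyperplane section usually crosses itself. A divisor on one of its branches then meets another branch in codimension two, so its complement is not affine.

\paragraph{Proof outline.}
The proof has three steps.
\begin{enumerate}
\item We give a numerical criterion for a morphism to be affine. It allows different divisors to supply positivity along different parts of the boundary.
\item We prove Theorem \ref{main:descent}. We introduce correspondences called shears that extend a divisor from one branch to another while keeping its width small. Finitely many words in these shears give divisors that match up along all the crossings.
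\item We prove Theorem \ref{main:width}. On a finite cover of the space of curves with two points $p_0$ and $p_1$, we choose further points $p_2,\ldots,p_n$ that detect every degeneration. For $N_1\gg\cdots\gg N_n\gg0$, we pull back a fibration of a finite cover of the Jacobian along the section $\sum N_i(p_i-p_0)$. A height computation shows that the result is affine.
\end{enumerate}

\begin{remark}
Several ingredients have a history. The section $p_1-p_0$ of the Jacobian underlies both \cite{Loo95} and Grushevsky--Krichever's proof \cite{GK} of Diaz's theorem. The link between heights and electrical networks is part of Zhang's theory of admissible pairings \cite{Zhang}; see also \cite{HdJ}. Rapidly decreasing weights are familiar from Vojta's work \cite{Vojta}, and the high powers in our shears are modeled on Nagata's proof of Noether normalization. The relation between affineness and ample boundary divisors goes back to Goodman \cite{Goodman}.
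\end{remark}

\paragraph{Outline.}
The criterion is in \S\ref{section:criterion}, and Theorem \ref{main:descent} is proved in \S\ref{section:descent}. After a short study of width in \S\ref{section:width}, we prove Theorem \ref{main:width} in \S\ref{section:jacobian}.

\paragraph{Conventions.}
Varieties are reduced and quasiprojective, but may be reducible. Divisors are $\Q$-Cartier. We write line bundles additively and omit most pullbacks from the notation. A curve called $\Gamma$ is complete and irreducible. We often use Chevalley's theorem that a variety with an affine finite cover is affine. In particular, a finite union of closed affine subvarieties is affine.

\section{Recognizing affine morphisms}\label{section:criterion}

In this section, we translate affineness into inequalities between intersection numbers.

\paragraph{Models.}
A {\em compactification} of a variety $U$ is a projective variety $V$ containing $U$ as a dense open set, together with an effective Cartier divisor $\delta$ with support $V\setminus U$. A {\em model} is a blowup of $V$ along a closed subscheme disjoint from $U$. A model of a model is a model, and every morphism from $U$ to a projective variety extends to some model \cite[I.5.1.4 and I.5.7.12]{RG}. We pass to higher models freely.

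A {\em boundary divisor} is a divisor on a model that is supported off $U$. It lies between $-a\delta$ and $a\delta$ for some $a$. If $A$ is ample on $V$, then on any model a small multiple $E$ of the exceptional divisor satisfies
\begin{equation}\label{eqn:small}
0\le E\le\delta/2\quad\text{and}\quad A-E\text{ is ample.}
\end{equation}

\paragraph{Positive parts.}
Assume that $U$ is irreducible. A {\em boundary valuation} is a discrete valuation $\nu$ of $k(U)/k$ with $\nu(\delta)>0$. Every irreducible closed subset of the boundary of a model is the center of one.

Let $L$ be a divisor on a model with $L|_U\le0$. On a higher model, we can write $L=L^+-L^-$ with $L^+$ and $L^-$ effective and disjoint. Indeed, after scaling we can assume that $L$ is Cartier. Its canonical rational section gives a morphism $U\to\PP(\cO\oplus\cO(L))$, which we extend to a model, and we pull back the zero and infinity sections. Note that $L^+$ is a boundary divisor. If $\nu$ has center a curve $\Gamma$, then $\Gamma$ lies in $L^-$ exactly when $\nu(L)<0$. Thus
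\begin{equation}\label{eqn:plus}
L^+\cdot\Gamma=0\ \text{ if }\nu(L)<0,\qquad L^+\cdot\Gamma\ge L\cdot\Gamma\ \text{ if }\nu(L)\ge0.
\end{equation}

\paragraph{The criterion.}
When a morphism $\phi$ is given, we call a curve {\em vertical} if $\phi$ contracts it.

\begin{proposition}\label{prop:criterion}
Let $(V,\delta)$ compactify an irreducible variety $U$, let $A$ be ample on $V$, and let $\phi\colon V\to T$ be a morphism to a projective variety. Let $L_1,\ldots,L_r$ be divisors on a model $V_1$ with $L_i|_U\le0$. Assume the following.
\begin{itemize}
\item[(a)] There is no complete vertical curve in $U$.
\item[(b)] For each boundary valuation $\nu$, some $i$ satisfies $\nu(L_i)\ge2\nu(\delta)$.
\item[(c)] Let $\nu$ be a boundary valuation whose center on $V_1$ is a vertical curve $\Gamma$. If $\nu(L_i)\ge0$ and $\nu(L_j)<\nu(\delta)$ for all $j<i$, then $L_i\cdot\Gamma\ge A\cdot\Gamma$.
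\end{itemize}
Then $\phi|_U$ is affine.
\end{proposition}

\begin{proof}
Condition (c) persists on higher models by the projection formula. We define boundary divisors $D_i$ by descending induction, starting with $D_{r+1}=0$. On a model carrying $D_{i+1}$ and $L_i$, choose $E_i$ as in \eqref{eqn:small}. Choose $C_i\ge1$ such that $C_i(A-E_i)+D_{i+1}-A$ is ample, and set
\[D_i=C_i(L_i-E_i)^++D_{i+1}.\]
By (b), we have $\nu(D_1)\ge\nu(\delta)$ for all boundary valuations $\nu$.

Let $\Gamma$ be a vertical curve in the boundary of a model carrying all these divisors, and let $\nu$ have center $\Gamma$. Let $i$ be the first index with $\nu(L_i-E_i)\ge0$, which exists by (b). Then (c) applies to $i$, so \eqref{eqn:plus} gives
\[D_1\cdot\Gamma=D_i\cdot\Gamma\ge\big(C_i(A-E_i)+D_{i+1}\big)\cdot\Gamma\ge A\cdot\Gamma.\]
Choose $E$ as in \eqref{eqn:small} on this model, and normalize the model. Some multiple $D$ of $D_1-E$ is then an effective Cartier divisor whose support is the whole boundary. The above inequality shows that $\cO_D(D)$ is ample relative to $T$.

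Now restrict to the preimage of an affine open set $T'\subset T$. For $m\gg0$, the sheaf $\cO_D(mD)$ is globally generated and has no $\HH^1$. The maps $\HH^1(\cO((m-1)D))\to\HH^1(\cO(mD))$ are thus eventually surjective. These are noetherian $\cO(T')$-modules, so the maps are eventually bijective. Hence all sections of $\cO_D(mD)$ lift, and $\cO(mD)$ is globally generated. It defines a proper morphism to some $\PP^N\times T'$ under which the complement of $D$ is the preimage of $\mathbb A^N\times T'$. By (a), this complement is finite over $\mathbb A^N\times T'$, so it is affine. Chevalley's theorem lets us undo the normalization.
\end{proof}

\paragraph{A converse.}
We also need the following relative form of a theorem of Goodman \cite{Goodman}.

\begin{lemma}\label{lem:goodman}
Let $T$ be a projective variety with an ample divisor $H$. Let $X$ be a variety with finitely many morphisms $\phi_\sigma\colon X\to T$ and closed subvarieties $X_\sigma$ such that $\phi_\sigma|_{X_\sigma}$ is affine. Then $X$ has a compactification $(\ol X,\delta)$ to which the $\phi_\sigma$ extend, with boundary divisors $D_\sigma\ge2\delta$ on $\ol X$ such that $D_\sigma+C\phi_\sigma^*H$ is ample on the closure $\ol X_\sigma$ for $C\gg0$.
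\end{lemma}

\begin{proof}
Start with any compactification $(V,\delta)$ to which the $\phi_\sigma$ extend, and an ample line bundle $A$ on $V$. Fix $\sigma$, and let $j\colon X_\sigma\to V_\sigma$ be the inclusion into its closure. Let $T'\subset T$ be the complement of a divisor in some $|eH|$, so $X'=X_\sigma\cap\phi_\sigma^{-1}(T')$ is affine. If $O\subset V_\sigma$ is an affine open set lying over $T'$, then $O\cap X'$ is closed in $O\times X'$. The sections of $A^{-1}$ over $X'$ therefore generate $j_*j^*A^{-1}$ over $O$. Each such section extends to $X_\sigma$ after twisting by a multiple of $H$.

It follows that for some $e$ and $c$, finitely many sections of $e\phi_\sigma^*H-A$ over $X_\sigma$ generate a fractional ideal $\mathfrak b$ on $V_\sigma$ with $\cO\subseteq\mathfrak b\subseteq\cO(c\delta)$. Let $\mathfrak a_\sigma\subset\cO_V$ be the preimage of the ideal $\mathfrak b(-c\delta)$. It contains $\cO(-c\delta)$.

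Let $\ol X$ be the blowup of the product of the $\mathfrak a_\sigma$, and let $E_\sigma$ be the divisor cut out by $\mathfrak a_\sigma$. Then $D'_\sigma=c\delta-E_\sigma$ is effective, and $D'_\sigma+e\phi_\sigma^*H-A$ is globally generated on $\ol X_\sigma$. For small $\epsilon>0$, applying \eqref{eqn:small} to the ample divisor $A/\epsilon+\delta$ gives a boundary divisor $F\ge\epsilon\delta/2$ with $A+F$ ample on $\ol X$. Take $D_\sigma$ to be a large multiple of $D'_\sigma+F$.
\end{proof}

\section{Descending from a finite cover}\label{section:descent}

In this section, we prove Theorem \ref{main:descent}. An affine stratification over an extension of $k$ can be spread out over a finitely generated $k$-algebra and then specialized to $k$. We can thus assume that $k$ is uncountable. Varieties of width $0$ are affine, so by induction it is enough to prove the following.

\begin{proposition}\label{prop:step}
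Let $q\ge1$, and let $X$ be a variety of width at most $q$. Then there is a closed subvariety $Z\subset X$ of width at most $q-1$ such that $X\setminus Z$ is affine.
\end{proposition}

We put $X$ in a normal form in \S\ref{section:normalform} and construct the pieces of $Z$ in \S\ref{section:words}. We bound their width in \S\ref{section:wordwidth} and assemble them in \S\ref{section:assemble}.

\subsection{A normal form}\label{section:normalform}

Let $\bY=(\PP^1)^n$ and $\bT=(\PP^1)^m$, with coordinates $y_i$ and $t_j$. Let $A=\cO(1,\ldots,1)$ on $\bY\times\bT$. A {\em type} is a $q$-element subset $\sigma\subset\{1,\ldots,n\}$. It gives a projection $y_\sigma\colon\bY\to(\PP^1)^q$ and a class $\Phi_\sigma=y_\sigma^*\cO(1,\ldots,1)$.

Suppose that we are given a compactification $(\ol X,\delta)$ of $X$, a finite morphism $\ol X\to\bY\times\bT$, a constant $C_0\ge1$, and a boundary divisor $D_\sigma\ge2\delta$ on $\ol X$ for each type. For $I\subset\{1,\ldots,m\}$, let $\ol X_I$ be the locus where $t_j=0$ for all $j\in I$, and let $X_I=\ol X_I\cap X$. A type $\sigma$ is {\em allowed} for $I$ if
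\begin{equation}\label{eqn:allowed}
y_\sigma|_{X_I}\text{ is affine}\quad\text{and}\quad D_\sigma+C_0\Phi_\sigma-A\text{ is nef on }\ol X_I.
\end{equation}
It is then allowed for every larger set. Call $I$ {\em good} if some type is allowed for it. We say that $X$ is in {\em normal form} if it is the union of the $X_I$ with $I$ good.

\begin{lemma}\label{lem:normalform}
It is enough to prove Proposition \ref{prop:step} for varieties in normal form.
\end{lemma}

\begin{proof}
Let $\pi\colon X'\to X$ be a finite cover, and suppose that a finite group acts on $X'$ over $X$, transitively on each fiber. If $Z'\subset X'$ satisfies the conclusion of the proposition, then so does $\pi(Z')\subset X$. Indeed, the preimage of $X\setminus\pi(Z')$ is the intersection of the translates of the affine open set $X'\setminus Z'$. We use this observation twice, both times for covers pulled back from quotient maps $(\PP^1)^e\to\PP^e$. Here we view $\PP^e$ as the space of binary forms of degree $e$.

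Take a finite cover of $X$ with an affine morphism to $(\PP^1)^q$, and let $Y$ be its image in $X\times(\PP^1)^q$. Then $Y$ is also a finite cover of $X$ that is affine over $(\PP^1)^q$. Consider one of the $q$ projections of $Y$ to $X\times\PP^1$. Twist its ideal sheaf so that it is globally generated, and multiply the generators by all binary forms of degree $\dim X$. The resulting sections span a space of dimension greater than $\dim X$ on every fiber $\{x\}\times\PP^1$. A general one therefore vanishes identically on no fiber, and defines a morphism $X\to\PP^e$.

Pulling back $(\PP^1)^e\to\PP^e$ along these $q$ morphisms gives a cover $X'\to X$ with a morphism $y\colon X'\to\bY$ recording all the roots. For a type $\sigma$ that selects one root of each form, let $X'_\sigma$ be the locus where $(x,y_\sigma)\in Y$. These loci cover $X'$. Each is finite over $Y$, so $y_\sigma$ is affine on it. Lemma \ref{lem:goodman} gives a compactification $\ol X'$ and divisors $D_\sigma$. For the other types, set $D_\sigma=2\delta$.

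Next, choose a nonempty finite set of nonzero sections $w$ of a very ample line bundle on $\ol X'$ such that each $\ol X'_\sigma$ is the common zero set of some of them. For each $w$, embed $\ol X'$ in a space of binary forms so that $w$ becomes evaluation at $0\in\PP^1$. Pull back the root covers again, and let $t_1,\ldots,t_m$ be all the new roots. The resulting cover of $\ol X'$ is finite over $\bY\times\bT$. On it, each locus $\{w=0\}$ is a union of loci $\{t_j=0\}$. The preimage of $\ol X'_\sigma$ is thus a union of sets of the form $\ol X_I$. After scaling up the $D_\sigma$ and taking $C_0$ large, the type $\sigma$ is allowed for all of these $I$.
\end{proof}

For the rest of this section, $X$ is in normal form.

\subsection{Shears and words}\label{section:words}

The constructions in this subsection take place on $\bY\times\bT$ and do not involve $X$.

\paragraph{The cone.}
Let $u,v$ be the coordinates on $\PP^1$, with $u$ vanishing at $0$. Let $\mu_1,\ldots,\mu_{2^q}$ be the multilinear monomials on $(\PP^1)^q$, with $\mu_1$ the product of the $u$'s. Let $K\subset\PP^{2^q}$ be the projective cone over the Segre embedding $(\mu_1:\cdots:\mu_{2^q})$. It has dimension $q+1$, coordinates $\kappa_0,\ldots,\kappa_{2^q}$, and vertex $o=(1:0:\cdots:0)$. For $s\in\PP^1$, let $K_s$ be the $q$-dimensional hyperplane section $u(s)\kappa_0=v(s)\kappa_1$.

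\paragraph{Shears.}
A {\em letter} is a pair $\lambda=(j,\sigma)$ with $1\le j\le m$ and $\sigma$ a type. Fix $d>n+m+2q+2$. For each letter $\lambda$ and each $1\le i\le n$, choose a form of tridegree $(d,d,d)$ on $\PP^1\times\PP^1\times\PP^{2^q}$ of the shape
\[P_{\lambda,i}(x',x,\kappa)=\big(u(x')v(x)-v(x')u(x)\big)^d\kappa_0^d+(\text{a form that vanishes for }\kappa=o).\]
We take this collection of forms to be very general.

Fix also an exponent $N\ge1$. For $\lambda=(j,\sigma)$, let $\xi\in(\PP^1)^q$ be the result of raising each coordinate of $y_\sigma$ to the power $N$. Let $B_\lambda$ be the blowup of $\bY\times\bT$ along the complete intersection $\mu_1(\xi)=u(t_j)=0$. Its exceptional fibers are copies of $\PP^1$. The formula
\[\kappa=\big(v(t_j)\mu_1(\xi):u(t_j)\mu_1(\xi):u(t_j)\mu_2(\xi):\cdots:u(t_j)\mu_{2^q}(\xi)\big)\]
defines a morphism $\kappa\colon B_\lambda\to K$, whose value always lies in $K_{t_j}$. It takes each exceptional fiber onto a line through $o$. Subtracting the exceptional divisor from $\{t_j=0\}$ gives an effective Cartier divisor $S$, which maps onto $\{t_j=0\}\subset\bY\times\bT$. We have $\kappa(S)=o$ and
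\begin{equation}\label{eqn:class}
\kappa^*\cO(1)=N\Phi_\sigma+S.
\end{equation}

The {\em shear} associated to $\lambda$ is
\[\Sigma_\lambda=\{(b,y')\in B_\lambda\times\bY\mid P_{\lambda,i}(y'_i,y_i(b),\kappa(b))=0\text{ for }1\le i\le n\}.\]
If $b$ lies over $(y,t)$, we say that the point $(b,y')$ {\em moves $y$ to $y'$ over $t$}. For $b\in S$, the equations say that $y'=y$. This gives the following property.
\begin{itemize}
\item[$(\dagger)$] If $t_j=0$, then $\Sigma_\lambda$ moves $y$ to itself over $t$. It moves $y$ to nothing else unless $y_i=0$ for some $i\in\sigma$.
\end{itemize}

\paragraph{Words.}
A {\em word} is a sequence
\[\omega=(j_1,\sigma_1)\cdots(j_r,\sigma_r)\,[i,\sigma_{r+1}]\]
consisting of $r\ge0$ letters with distinct indices $j_a$, followed by a type $\sigma_{r+1}$ and an element $i\in\sigma_{r+1}$. There are only finitely many words. Let $\cP_\omega$ be the projective variety of all the following data:
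\begin{itemize}
\item points $t\in\bT$ and $y^{0},\ldots,y^{r}\in\bY$ with $y^{r}_i=0$, and
\item for $1\le a\le r$, a point of $\Sigma_{(j_a,\sigma_a)}$ that moves $y^{a-1}$ to $y^{a}$ over $t$.
\end{itemize}
Let $H_\omega$ be the image of the morphism $(y^0,t)\colon\cP_\omega\to\bY\times\bT$.

\begin{lemma}\label{lem:generic}
The following hold.
\begin{enumerate}
\item None of the binary forms $P_{\lambda,i}(\,\cdot\,,x,\kappa)$ with $(x,\kappa)\in\PP^1\times K$ is zero.
\item Fix a letter $\lambda$, a type $\tau$, and points $y,y'\in\bY$ and $s\in\PP^1$. Then only finitely many $\kappa\in K_s$ satisfy $P_{\lambda,i}(y'_i,y_i,\kappa)=0$ for all $i\in\tau$.
\item For every $N$ and every word $\omega$, the morphism $\cP_\omega\to\bY\times\bT$ is finite. Its image $H_\omega$ is a hypersurface that contains no slice $\bY\times\{t\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
These are countably many constructible conditions on the forms, so we must show that each holds generically. Consider distinct points $\kappa^1,\ldots,\kappa^d\in K\setminus\{o\}$ and any $x^1,\ldots,x^d\in\PP^1$. For each $l$, some form of degree $d$ is nonzero at $\kappa^l$ and vanishes at $o$ and the other $d-1$ points. Hence the $d$ binary forms $P_{\lambda,i}(\,\cdot\,,x^l,\kappa^l)$ can be prescribed arbitrarily and independently. We refer to this as interpolation.

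Conclusion 1 is clear for $\kappa=o$. At any other point, its failure imposes $d+1$ conditions, while $(x,\kappa)$ has only $q+2$ parameters.

For Conclusion 2, cut $K_s$ by the $q$ equations one at a time. By interpolation, vanishing on a given positive-dimensional subvariety imposes at least $d$ conditions on an equation. Failure thus has codimension at least $d$, while $(y_\tau,y'_\tau,s)$ has only $2q+1$ parameters.

We prove Conclusion 3 by induction on $r$, the case $r=0$ being clear. Write $\omega=\lambda\omega'$ with $\lambda=(j,\sigma)$. By Conclusion 1, the scheme $\Sigma_\lambda$ is finite and flat over $B_\lambda$. It follows that $\cP_\omega\to B_\lambda$ is finite. Its image $\widetilde H$ is the zero set of a section of a line bundle, namely the norm from $\Sigma_\lambda$ of the equation of $H_{\omega'}$ evaluated at $(y',t)$.

Let $F\subset B_\lambda$ be either an exceptional fiber or a slice $\bY\times\{t\}$ with $t_j\ne0$. We claim that $F\not\subset\widetilde H$. On $F$, the point $t$ is constant and $\kappa$ is not, so we can choose $d$ points of $F$ with distinct images in $K\setminus\{o\}$. Since $H_{\omega'}$ does not contain $\bY\times\{t\}$, asking one of these points to lie in $\widetilde H$ is a nontrivial closed condition on the $n$ binary forms at that point. The forms $P_{\lambda,i}$ play no role in $H_{\omega'}$, because $j$ does not occur in $\omega'$. By interpolation, $F\subset\widetilde H$ therefore imposes at least $d$ conditions on them. As $F$ has at most $n+m$ parameters, the claim follows.

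Thus $\widetilde H$ has pure codimension one and is finite over $\bY\times\bT$, and $H_\omega$ contains no slice with $t_j\ne0$. By $(\dagger)$, its intersection with a slice with $t_j=0$ lies in $H_{\omega'}\cup\{\mu_1(\xi)=0\}$, which is a proper subset of that slice.
\end{proof}

\subsection{The width of a word}\label{section:wordwidth}

A word $\omega$ as above is {\em $I$-admissible} if no $j_a$ lies in $I$ and if $\sigma_a$ is allowed for $I\cup\{j_1,\ldots,j_{a-1}\}$ for all $1\le a\le r+1$.

\begin{lemma}\label{lem:wordwidth}
For $N$ sufficiently large, $X_I\cap H_\omega$ has width at most $q-1$ whenever $\omega$ is $I$-admissible.
\end{lemma}

Here and below, we also write $H_\omega$ for its preimage in $X$.

\begin{proof}
Let $\ol P=\ol X_I\times_{\bY\times\bT}\cP_\omega$, and let $P\subset\ol P$ be the preimage of $X_I$. By Lemma \ref{lem:generic}, this is a finite cover of $X_I\cap H_\omega$. The coordinates of $y^r$ indexed by $\sigma_{r+1}\setminus\{i\}$ give a morphism $\phi\colon\ol P\to(\PP^1)^{q-1}$. We will show that $\phi|_P$ is affine.

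Let $A^a$ and $\Phi^a_\tau$ be the pullbacks of $A$ and $\Phi_\tau$ under $(y^a,t)$. The class $A^0=A$ is ample on $\ol P$. Let $S_a$ and $\Lambda_a$ be the pullbacks of $S$ and $\kappa^*\cO(1)$ from the $a^{\text{th}}$ letter.

\smallskip\noindent{\em Step 1: the choice of $N$.}
For each letter $\lambda$, consider the projective variety of tuples $(y,s,\kappa,y')$ with $\kappa\in K_s$ that satisfy the $n$ equations $P_{\lambda,l}(y'_l,y_l,\kappa)=0$. It does not depend on $N$. By Lemma \ref{lem:generic}, its projections to $(y,s,\kappa)$ and to each $(y,s,y'_\tau)$ are finite, so they pull ample classes back to ample classes. There is thus a constant $C\ge1$, independent of $N$ and $\omega$, such that
\begin{equation}\label{eqn:compare}
\Lambda_a\cdot\Gamma\le C\,(A^{a-1}+\Phi^a_\tau)\cdot\Gamma
\quad\text{and}\quad
A^a\cdot\Gamma\le C\,(A^{a-1}+\Lambda_a)\cdot\Gamma
\end{equation}
for all curves $\Gamma\subset\ol P$, all types $\tau$, and all $1\le a\le r$. Take $N\ge6C^3C_0$.

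\smallskip\noindent{\em Step 2: every vertical curve $\Gamma$ satisfies}
\begin{equation}\label{eqn:bounded}
\Lambda_a\cdot\Gamma\le3C\,A^{a-1}\cdot\Gamma\qquad(1\le a\le r).
\end{equation}
Call $a$ {\em small} if some type $\tau$ satisfies $\Phi^a_\tau\cdot\Gamma\le A^a\cdot\Gamma/(2C^2)$. In that case, \eqref{eqn:compare} gives
\[\Lambda_a\cdot\Gamma\le C\,A^{a-1}\cdot\Gamma+\tfrac12(A^{a-1}+\Lambda_a)\cdot\Gamma,\]
which implies \eqref{eqn:bounded} for $a$. The index $r$ is small, since $y^r_{\sigma_{r+1}}$ is constant on $\Gamma$. Suppose that $a\ge1$ is small. If $\Gamma\subset S_a$, then $y^{a-1}=y^a$ on $\Gamma$, so $a-1$ is small. Otherwise $S_a\cdot\Gamma\ge0$, and \eqref{eqn:class} gives
\[N\,\Phi^{a-1}_{\sigma_a}\cdot\Gamma\le\Lambda_a\cdot\Gamma\le3C\,A^{a-1}\cdot\Gamma.\]
Again $a-1$ is small. Every index is therefore small, which proves \eqref{eqn:bounded}.

\smallskip\noindent{\em Step 3: applying the criterion.}
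Define
\[L_a=D_{\sigma_a}-\frac{C_0}{N}S_a\quad(1\le a\le r),\qquad L_{r+1}=D_{\sigma_{r+1}}.\]
We claim that
\begin{equation}\label{eqn:half}
L_a\cdot\Gamma\ge\tfrac12A\cdot\Gamma\quad\text{for all vertical curves }\Gamma\subset S_1\cap\cdots\cap S_{a-1}.
\end{equation}
On such a curve, $y^{a-1}=y^0$ and $t_{j_1}=\cdots=t_{j_{a-1}}=0$. Admissibility and \eqref{eqn:allowed} give $(D_{\sigma_a}+C_0\Phi^{a-1}_{\sigma_a})\cdot\Gamma\ge A\cdot\Gamma$. For $a=r+1$ this proves the claim, as $\Phi^r_{\sigma_{r+1}}\cdot\Gamma=0$. For $a\le r$, we use \eqref{eqn:class} and \eqref{eqn:bounded} to get
\[L_a\cdot\Gamma=(D_{\sigma_a}+C_0\Phi^{a-1}_{\sigma_a})\cdot\Gamma-\frac{C_0}{N}\Lambda_a\cdot\Gamma\ge\Big(1-\frac{3CC_0}{N}\Big)A\cdot\Gamma\ge\tfrac12A\cdot\Gamma.\]

Let $U$ be an irreducible component of $P$, with closure $V$. We apply Proposition \ref{prop:criterion} to the ample class $A/2$ and the $L_a$, omitting those $a\le r$ with $V\subset S_a$. Condition (b) holds because $L_{r+1}\ge2\delta$. If $b\le r$ and $\nu(L_b)<\nu(\delta)$, then $\nu(S_b)>0$, so the center of $\nu$ lies in $S_b$. Condition (c) thus follows from \eqref{eqn:half}. For (a), suppose that $\Gamma\subset U$ is vertical. Let $a$ be the first index with $\Gamma\not\subset S_a$, or $r+1$ if there is none. Since $\Gamma$ misses the boundary, $L_a\cdot\Gamma\le0$, contradicting \eqref{eqn:half}.
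\end{proof}

\subsection{Assembling the words: the proof of Proposition \ref{prop:step}}\label{section:assemble}

\begin{proof}[Proof of Proposition \ref{prop:step}]
Fix $N$ as in Lemma \ref{lem:wordwidth}. Let $Z$ be the union of the sets $X_I\cap H_\omega$, where $I$ is good and $\omega$ is $I$-admissible. This is a finite union, so $Z$ is closed and has width at most $q-1$.

Fix a good set $I'$ and a type $\tau$ allowed for it. We claim that
\begin{equation}\label{eqn:exact}
Z\cap X_{I'}=\bigcup_{\omega\text{ is }I'\text{-admissible}}X_{I'}\cap H_\omega.
\end{equation}
Consider $x\in X_{I'}\cap X_I\cap H_\omega$ with $\omega$ an $I$-admissible word. Choose a point of $\cP_\omega$ over $x$, with chain $y^0,\ldots,y^r$. We alter $\omega$ in two ways, keeping $x$ in the associated hypersurface.

First, read the letters from left to right. When we reach a letter with $j_a\in I'$, we have $t_{j_a}(x)=0$. By $(\dagger)$, either $y^a=y^{a-1}$, or $y^{a-1}_l=0$ for some $l\in\sigma_a$. In the first case, delete the letter and continue. In the second, replace the letter and everything after it by $[l,\sigma_a]$. The result is an $(I\cup I')$-admissible word.

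Second, for each $j\in I\setminus I'$, add the letter $(j,\tau)$ at the front. Since $t_j(x)=0$, these letters can move $y^0$ to itself. The result is an $I'$-admissible word whose hypersurface contains $x$. This proves \eqref{eqn:exact}.

The words $[l,\tau]$ with $l\in\tau$ are $I'$-admissible. Removing their hypersurfaces from $X_{I'}$ leaves the preimage of $(\PP^1\setminus\{0\})^q$ under $y_\tau$, which is affine by \eqref{eqn:allowed}. Every $H_\omega$ is a Cartier divisor in the smooth variety $\bY\times\bT$, so removing the others preserves affineness. By \eqref{eqn:exact}, the variety $X_{I'}\setminus Z$ is affine. These finitely many closed subvarieties cover $X\setminus Z$, which is therefore affine.
\end{proof}

\section{Width and proper morphisms}\label{section:width}

In this section, we show that compact fibers contribute exactly their dimension to the width.

\begin{lemma}\label{lem:proper}
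Let $\pi\colon U\to S$ be a proper surjective morphism of varieties whose fibers all have dimension $d$.
\begin{enumerate}
\item There is a finite cover $U'\to U$ and a morphism $\phi\colon U'\to\PP^d$ such that $(\pi,\phi)\colon U'\to S\times\PP^d$ is finite.
\item We have $\wid(U)=\wid(S)+d$.
\end{enumerate}
\end{lemma}

\begin{proof}
This is clear for $d=0$, so assume that $d\ge1$. Let $\psi\colon U\to\PP^M$ be finite on each fiber of $\pi$. Call a hypersurface $H$ of degree $m$ {\em bad} if $\psi^{-1}(H)$ contains a $d$-dimensional component of some fiber. A positive-dimensional variety imposes at least $m+1$ conditions on $H$, so the bad hypersurfaces lie in a closed set of codimension at least $m+1-\dim S$. For any other $H$, all fibers of $\psi^{-1}(H)\to S$ have dimension $d-1$.

For Conclusion 1, take $\psi$ to be an embedding, and let $e=\dim U$. For $m\gg0$, general forms $f_0,\ldots,f_e$ of degree $m$ have no common zero on $U$, and their span contains no bad hypersurface. The locus $\sum f_iu^iv^{e-i}=0$ in $U\times\PP^1$ is then a finite cover of $U$ whose fibers over $S\times\PP^1$ have dimension $d-1$. Do this $d$ times, and compose with $(\PP^1)^d\to\PP^d$.

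Conclusion 1 implies that $\wid(U)\le\wid(S)+d$. For the reverse inequality, replace $U$ by a finite cover with an affine morphism $\psi\colon U\to\PP^q$. This is finite on the fibers of $\pi$. Choose $H$ that is not bad. Since $H$ is finite over $\PP^{q-1}$, the variety $\psi^{-1}(H)$ has width at most $q-1$. We conclude by induction on $d$.
\end{proof}

\section{The width of the moduli space}\label{section:jacobian}

In this section, we prove Theorem \ref{main:width}. By \cite[\S2.24]{deJong}, there is an irreducible projective variety $\ol M$ with a stable genus $g$ curve $\ol\cC\to\ol M$ whose classifying map $\ol M\to\ol\M_g$ is a finite cover. Let $\cC\to M$ be the part over $\M_g$. From now on, $\delta$ is the pullback of the boundary divisor of the moduli stack. Our goal is the following.

\begin{proposition}\label{prop:square}
The variety $\cC\times_M\cC$ has width at most $g$.
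\end{proposition}

\begin{proof}[Proof of Theorem \ref{main:width}, assuming Proposition \ref{prop:square}]
Apply Lemma \ref{lem:proper} to $\cC\times_M\cC\to\M_g$, and then to $\M_{g,n}^{\mathrm{rt}}\to\M_g$. This gives the bounds for $\M_g$ and $\M^{\mathrm{rt}}_{g,n}$. The bound for $\M_{g,n}$ follows because the forgetful map $\M_{g,n}\to\M_{g,1}=\M_{g,1}^{\mathrm{rt}}$ is affine.
\end{proof}

\subsection{Points that detect degenerations}

Let $X$ be a variety over $M$ with sections $p_0,\ldots,p_n$ of the pulled back curve. A {\em trait} of $X$ is a point of $X$ over the fraction field of a complete discrete valuation ring $R\supset k$ with algebraically closed residue field. Write $\nu$ for the valuation and $\varpi$ for a uniformizer. A boundary valuation on a variety over $X$ gives a trait, by completing and extending the residue field.

The curve over a trait has a semistable minimal regular model $\cX\to\operatorname{Spec}R$. The dual graph of its special fiber has $\nu(\delta)$ edges, and each $p_a$ specializes to a vertex. Give each edge resistance $1$, and let $r_{ab}$ be the effective resistance between the vertices of $p_a$ and $p_b$. Recall that effective resistance is a metric.

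\begin{lemma}\label{lem:points}
There is an irreducible finite cover $X\to\cC\times_M\cC$ with sections $p_0,\ldots,p_n$, where $p_0$ and $p_1$ are the two projections, such that:
\begin{enumerate}
\item at no point of $X$ are all the $p_i$ equal, and
\item for each trait, some $i$ satisfies $r_{0i}\ge\nu(\delta)/(24g)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal I$ be the ideal sheaf of the nodes of $\ol\cC\to\ol M$, so $\mathcal I=(x,y)$ near a node $xy=t$. After twisting by a high power of an ample line bundle, $\mathcal I$ is globally generated, and its sections span a space of dimension greater than $\dim M$ on each smooth fiber. We can thus choose generating sections such that neither they nor their pairwise sums vanish on a whole smooth fiber. Let $\mathcal F$ consist of these generators and their pairwise sums. Each $f\in\mathcal F$ cuts out a divisor in $\cC$ that is finite and flat over $M$, and we can assume that its degree is at least $3$. Let $X$ be an irreducible finite cover of $\cC\times_M\cC$ over which all these divisors split into sections $p_2,\ldots,p_n$. Conclusion 1 holds since the $f$ have no common zero on $\cC$.

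Consider a trait with $\nu(\delta)>0$. Its stable model has a node $xy=\varpi^m$ with $m\ge\nu(\delta)/(3g)$. Some generator or some sum of two generators has the form $f=\alpha x+\beta y$ at this node, with $\alpha$ and $\beta$ units. On the special fiber, $f$ has an isolated zero of length $2$ there. Hence at least one section $p_a$ of the divisor of $f$ passes through the node, and at least one section $p_b$ does not. Along $p_a$ we have $\nu(x)=\nu(y)=m/2$. It thus specializes to the midpoint of the chain of $m$ edges coming from the node, while $p_b$ specializes outside the interior of this chain. Identifying all vertices outside that interior can only lower resistance, so $r_{ab}\ge m/4$. One of $r_{0a}$ and $r_{0b}$ is therefore at least $m/8$.
\end{proof}

\subsection{Heights}

Fix $X$ as in Lemma \ref{lem:points}. Choose a compactification $\ol X$ over $\ol M$ on which each pair $(p_a,p_b)$ extends to a family of stable $2$-pointed curves.

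\paragraph{Tautological classes.}
Let $K_a$ be the pullback of $\omega_{\ol\cC/\ol M}$ under $p_a$. For $a\ne b$, let $\Delta_{ab}$ be the pullback under $(p_a,p_b)$ of the line bundle of the rational tail divisor in $\ol\M_{g,2}$. The class $K_a+\Delta_{ab}$ is then the pullback of the cotangent line at the first marked point. Keel \cite[Theorem 0.4]{Keel} proved that the cotangent line classes on $\ol\M_{g,1}$ and $\ol\M_{g,2}$ are nef, and that they are big on every irreducible subvariety not contained in the boundary. In particular, $K_a$ and $K_a+\Delta_{ab}$ are nef.

For a divisor $z=\sum n_ap_a$ of degree $0$, set
\[Q(z)=\sum_an_a^2K_a-2\sum_{a<b}n_an_b\Delta_{ab}.\]
Let $\langle\cdot,\cdot\rangle$ be the Deligne pairing \cite{Deligne}. On $X$, we have $Q(z)=-\langle z,z\rangle$. Over a trait, $K_a$ and $\Delta_{ab}$ become $p_a^*\omega_{\cX/R}$ and $p_a^*\cO_\cX(p_b)$, since log dualizing sheaves pull back under stabilization. The same identity thus holds over $R$, with the pairing computed on $\cX$.

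\paragraph{Energy.}
Let $L$ be a line bundle on $\cX$ of total degree $0$. Its {\em energy} is $E(L)=-\Xi^2$, where $\Xi$ is a $\Q$-divisor supported in the special fiber such that $L+\Xi$ has degree $0$ on every component. The intersection matrix of the special fiber is the negative of the graph Laplacian. Hence $E$ is a quadratic form with $E(p_a-p_b)=r_{ab}$.

\paragraph{The Jacobian.}
Let $J\to X$ be the Jacobian. The rule $L\mapsto-\langle L,L\rangle$ defines a line bundle $\theta$ on $J$. It represents twice the principal polarization, so it is relatively ample, and there is a canonical isomorphism $[2]^*\theta\cong4\theta$. Choose $e\ge1$ and a line bundle $\beta$ on $\ol X$ such that $e\theta+\beta$ embeds $J$ in a projective space $\PP$. Let $\ol J$ be the closure of $J$ in $\PP\times\ol X$, and let $\Theta$ be the nef line bundle $\cO(1)$ on it.

A divisor $z$ as above gives a section of $J$, which extends to a morphism from a model of $X$ to $\ol J$. The line bundle
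\[F(z)=eQ(z)+\beta-z^*\Theta\]
is canonically trivial on $X$, so we can regard it as a boundary divisor. The next lemma is a form of the standard comparison between naive and canonical local heights. Its proof is Tate's telescoping argument; compare \cite{Silverman,Zhang}.

\begin{lemma}\label{lem:height}
There is an integer $c\ge1$ such that $|\nu(F(z))-eE(z)|\le c\,\nu(\delta)$ for all $z$ and all traits.
\end{lemma}

\begin{proof}
On the closure of the graph of $[2]$ in $\ol J\times_{\ol X}\ol J$, the isomorphism $[2]^*(\Theta-\beta)\cong4(\Theta-\beta)$ has zeros and poles only along $\delta$. Choose $c$ such that its divisor lies between $-3c\delta$ and $3c\delta$.

Fix a trait. A line bundle $L$ of total degree $0$ on $\cX$ gives an $R$-point $\ell$ of $\ol J$. Both $\ell^*(\Theta-\beta)$ and $\langle L,L\rangle^{\otimes(-e)}$ are lattices in the generic fiber of $\ell^*(e\theta)$. Write the first as $\varpi^{f(L)}$ times the second, and set $h(L)=f(L)-eE(L)$. Since $f(\cO(z))=\nu(F(z))$, we must bound $h$.

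Twisting $L$ by a divisor $\Xi$ in the special fiber decreases both $f(L)$ and $eE(L)$ by $e(2L\cdot\Xi+\Xi^2)$, so it does not change $h$. Up to such twists, there are only finitely many multidegrees. The line bundles of a fixed multidegree are the $R$-points of a translate $\mathcal G$ of $\Pic^0_{\cX/R}$. This is a separated scheme of finite type \cite[\S9.4]{BLR}, and it has a universal line bundle since $\cX$ has a section. The closure of the generic fiber in $\mathcal G\times\ol J$ is proper over $\mathcal G$. On this closure, our two lattices come from two line bundles that agree after inverting $\varpi$. Thus $f$ is bounded on each multidegree, and $h$ is bounded.

By the choice of $c$, we have $|h(2L)-4h(L)|\le3c\,\nu(\delta)$. Hence $4\sup|h|\le\sup|h|+3c\,\nu(\delta)$, and the lemma follows.
\end{proof}

\subsection{The fibration: the proof of Proposition \ref{prop:square}}

By Lemma \ref{lem:proper}, there is an irreducible finite cover $w\colon W\to J$ and a morphism $\phi\colon W\to\PP^g$ such that $W\to X\times\PP^g$ is finite. Choose a compactification $\ol W$ over $\ol X\times\PP^g$ and an ample line bundle $A$ on it. Since $W\to M$ is proper, the boundary is the support of $\delta$. Define the nef class
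\[\Psi=K_0+(K_0+\Delta_{01}).\]

\begin{lemma}\label{lem:dominate}
For each line bundle $H$ on a model of $W$, there are an integer $m\ge1$ and an effective boundary divisor $G$ such that $(m\Psi-G-H)\cdot\Gamma\ge0$ for all vertical curves $\Gamma$.
\end{lemma}

\begin{proof}
Set $\Psi'=\Psi+\phi^*\cO(1)$. Let $S$ be an irreducible subvariety of the model that meets $W$, and let $S_0\subset\ol\cC$ be its image under $p_0$. By Keel's theorem, $K_0$ is big on $S_0$. The generic fiber of $S\to S_0$ is finite over the product of a smooth curve with $\PP^g$, so the nef class $K_0+\Delta_{01}+\phi^*\cO(1)$ is ample on it. It follows that $\Psi'$ has positive top self-intersection on $S$.

Nakamaye's theorem, in the form proved by Birkar \cite{Birkar} for projective schemes over any field, says that the augmented base locus of a nef line bundle is the union of the positive-dimensional subvarieties on which it is not big. Hence for some $m$, the base locus of $m\Psi'-H$ lies in the boundary. Blow up the base ideal, and let $G$ be the exceptional divisor.
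\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:square}]
Given positive integers $N_1,\ldots,N_n$, set
\[z_i=\sum_{j=1}^iN_j(p_j-p_0)\qquad(0\le i\le n).\]
Let $Z\subset W$ be the locus where $w=z_n$. It is the preimage of a section of $J\to X$, so it is a finite cover of $\cC\times_M\cC$. We will choose the $N_i$ so that $\phi|_Z$ is affine.

\smallskip\noindent{\em Step 1: the choice of weights.}
We work by descending induction, with $N_{n+1}=1$. Once $N_{i+1},\ldots,N_n$ are chosen, we have a morphism
\[w_i=w-\sum_{j=i+1}^nN_j(p_j-p_0)\colon W\longrightarrow J.\]
It agrees with $z_i$ on $Z$, but does not depend on $N_1,\ldots,N_i$. Apply Lemma \ref{lem:dominate} to $H_i=w_i^*\Theta+(2c+2)\delta+A$ to get $m_i$ and $G_i$. Choose $b_i\ge1$ with $G_i+(4c+4)\delta\le b_i\delta$, and then choose
\[N_i\ge\max(2m_i,\ 24g\,e\,n\,b_i\,N_{i+1}).\]
When all the weights are chosen, define boundary divisors
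\[L_i=F(z_i)-F(z_{i-1})-G_i-(2c+2)\delta\qquad(1\le i\le n).\]
Let $\ol Z$ be the closure of $Z$ in a model carrying all the above divisors and morphisms.

\smallskip\noindent{\em Step 2: degrees.}
Let $\Gamma\subset\ol Z$ be a vertical curve, and let $i$ be such that
\begin{equation}\label{eqn:star}
\Delta_{0i}\cdot\Gamma\ge0\quad\text{and}\quad\Delta_{ij}\cdot\Gamma=\Delta_{0i}\cdot\Gamma\quad(1\le j<i).
\end{equation}
We claim that $L_i\cdot\Gamma\ge A\cdot\Gamma$. The class $Q_i=Q(z_i)-Q(z_{i-1})$ expands as
\[Q_i=N_i^2(K_0+K_i+2\Delta_{0i})+2N_i\sum_{j<i}N_j(K_0+\Delta_{0j}+\Delta_{0i}-\Delta_{ij}).\]
By \eqref{eqn:star} and nefness, each bracket has nonnegative degree on $\Gamma$. For $i=1$, the first bracket has degree at least $\Psi\cdot\Gamma/2$. For $i\ge2$, it has degree at least $K_0\cdot\Gamma$, while the bracket for $j=1$ has degree $(K_0+\Delta_{01})\cdot\Gamma$. As $N_1\ge N_i$, in both cases
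\[Q_i\cdot\Gamma\ge\tfrac12N_i^2\,\Psi\cdot\Gamma\ge m_i\Psi\cdot\Gamma\ge(G_i+H_i)\cdot\Gamma.\]
Since $z_i=w_i$ on $\ol Z$, the class of $L_i$ there is $eQ_i+z_{i-1}^*\Theta-G_i-H_i+A$. The claim follows because $\Theta$ is nef.

\smallskip\noindent{\em Step 3: valuations.}
Consider a trait with $d=\nu(\delta)>0$. We have
\[E(z_i)-E(z_{i-1})=N_i^2r_{0i}+N_i\sum_{j<i}N_j(r_{0i}+r_{0j}-r_{ij}),\]
and the triangle inequality gives $0\le r_{0i}+r_{0j}-r_{ij}\le2r_{0j}$. Lemma \ref{lem:height} therefore implies that
\begin{equation}\label{eqn:valuation}
N_i^2r_{0i}-(b_i-2)d\ \le\ \nu(L_i)\ \le\ eN_i^2r_{0i}+2eN_i\sum_{j<i}N_jr_{0j}-2d.
\end{equation}

\smallskip\noindent{\em Step 4: applying the criterion.}
We check the conditions of Proposition \ref{prop:criterion} on each irreducible component of $Z$.

For (a), let $\Gamma\subset Z$ be vertical. By Lemma \ref{lem:points}, there is a first $i$ such that $p_i$ is not identically $p_0$ on $\Gamma$. Then \eqref{eqn:star} holds, so $L_i\cdot\Gamma>0$. This is impossible, as $L_i$ is a boundary divisor.

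For (b), Lemma \ref{lem:points} gives $i$ with $r_{0i}\ge d/(24g)$. The lower bound in \eqref{eqn:valuation} then gives $\nu(L_i)\ge2d$.

For (c), assume that $\nu(L_i)\ge0$ and that $\nu(L_j)<d$ for $j<i$. The lower bound in \eqref{eqn:valuation} gives $N_j^2r_{0j}<b_jd$, so
\[N_jr_{0j}<\frac{d}{2enN_i}\qquad(j<i).\]
The upper bound in \eqref{eqn:valuation} now forces $eN_i^2r_{0i}\ge d$. Thus $r_{0i}>0$ and $r_{0i}>r_{0j}$, whence $r_{ij}>0$ for all $j<i$.

Let $\Gamma$ be the center of $\nu$. If $r_{ab}>0$, then over the generic point of $\Gamma$ the points $p_a$ and $p_b$ lie on different components of their stable $2$-pointed curve. This persists under specialization, so $\Gamma$ misses the rational tail divisor and $\Delta_{ab}\cdot\Gamma=0$. All the degrees in \eqref{eqn:star} therefore vanish, and (c) follows from Step 2.
\end{proof}

\end{document}
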